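\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\hdeg}{hdeg}

\begin{document}

\title{Differential identities for abelian functions of large dimension come from curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if an abelian function of bounded degree on a simple abelian variety of large dimension satisfies any algebraic differential equation of bounded order in a bounded number of variables, then the variety maps into a Jacobian with bounded exponent.
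\end{abstract}
\maketitle

\section{Introduction}

An old question about multiply periodic functions is which differential equations they can satisfy. On Jacobians there are many answers, among them Baker's equations for the hyperelliptic $\wp$-functions \cite{Ba,BEL}. Athorne \cite{At} arranges these, in genus at most three, into representations of $\mathfrak{sl}_2$, and asks for a treatment of other curves.

The basic identities stay small as the genus grows. The highest weight identity for $\wp_{3333}$ in \cite{At} has order four and involves three directions. The same is true of the KP equation, which holds on every Jacobian \cite{Kr1}. On an arbitrary abelian variety of dimension $g$, by contrast, a count of transcendence degrees produces an equation only when more than $g$ derivatives take part.

Converse statements have been proved one equation at a time. Jacobians are characterized by the KP equation \cite{Sh}, by a trisecant \cite{Kr2} and by the $\Gamma_{00}$ condition \cite{GS}, and Prym varieties by a pair of quadrisecants \cite{GK}. Closest to our subject, Krichever and Shiota \cite{KS1,KS2} showed that the abelian solutions of the KP, Toda and discrete Hirota equations come from curves. These results leave open whether some other small equation, integrable or not, has abelian solutions of large dimension unrelated to curves.

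The aim of this paper is to show that on simple abelian varieties this does not happen. We work over $\C$. Degrees of divisors are normalized in Section 2 so that a principal theta divisor has degree one. The degree of a function is that of its polar divisor, so $\wp_{ij}$ has degree two. We say that $f$ \emph{satisfies an equation of order $m$ in $n$ variables} if, for some linearly independent constant vector fields $\partial_1,\dots,\partial_n$, the functions $\partial^\beta f$ with $|\beta|\le m$ are algebraically dependent over $\C$.

\begin{theorem}\label{main}
For all positive integers $n,m,e$ there is a constant $C$ with the following property. Let $A$ be a simple abelian variety of dimension $g>C$. Suppose that a non-constant function of degree at most $e$ on $A$ satisfies an equation of order $m$ in $n$ variables. Then there are a smooth projective curve $\Gamma$ and a homomorphism $\iota:A\to J\Gamma$ with finite kernel such that
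\[\deg\iota^*\Theta_\Gamma\le C.\]
\end{theorem}

Nothing is assumed about the form or the degree of the equation, and $C$ does not depend on $g$. If $A$ is principally polarized with Picard number one, the conclusion says that $A$ is a Prym--Tyurin variety of exponent at most $C$, where we allow $\iota$ a finite kernel. In two variables the constants are explicit and we recover the data of finite-gap integration.

\begin{theorem}\label{maintwo}
If $n=2$, it suffices that $g>(4e+3)m^2$, and we can take
\[\deg\iota^*\Theta_\Gamma\le 6e(4e+3)m^2.\]
Moreover there is an effective divisor $\Delta$ on $\Gamma$, of degree at most $m$, such that $d\iota(\partial_1)$ and $d\iota(\partial_2)$ lie in the image of $H^0(\cO_\Delta(\Delta))\to H^1(\Gamma,\cO)$. Every point of $\Gamma\setminus\Delta$ carries a Bloch solution of the linearized equation.
\end{theorem}

It follows that the simple principally polarized varieties in Theorem \ref{main} depend on $O(g)$ moduli. It also follows that on a very general principally polarized variety the least order of an equation in two variables, for a function of bounded degree, has size exactly $\sqrt g$.

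The method starts from the observation that all $g$ first derivatives of a solution solve the linearized equation. A linear equation with so many solutions must have constant characteristics (Section 3). Its Fourier transform then lives on an affine spectral variety (Section 4), and a first Chern class measures a curve attached to that variety. We treat two variables in Section 5, any number in Section 6, and return to $\wp$-functions in Section 7.

The dictionary between differential modules and spectral data is due to Nakayashiki \cite{Na}, Laumon \cite{Lau}, Rothstein \cite{Ro} and Polishchuk--Rothstein \cite{PR}. Our linear theorems resemble the theorem of Gesztesy and Weikard \cite{GW} on elliptic potentials, with a count of solutions replacing their hypothesis of meromorphy.

\section{Degrees and differential operators}

Throughout, $A$ is a simple abelian variety, $K$ is its function field and $V$ is its space of constant vector fields. The fields $\partial_1,\dots,\partial_n$ span $W\subset V$. Non-trivial one-parameter subgroups are Zariski dense, so a function killed by a non-zero element of $V$ is constant.

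Fix an ample class $\lambda$ with $\lambda^g$ as small as possible, for instance a principal polarization. Put $\deg Z=Z\cdot\lambda^{g-1}/\lambda^g$. The degree of a coherent sheaf is that of its first Chern class. We use two facts.
\begin{itemize}
\item[(D1)] A non-zero effective divisor $Z$ has degree at least one. Indeed $Z$ is ample, so $\deg Z\ge(Z^g/\lambda^g)^{1/g}\ge1$.
\item[(D2)] A subsheaf of an iterated extension of line bundles from $\mathrm{Pic}^0(A)$ has degree at most zero.
\end{itemize}

Let $D=K[\partial_1,\dots,\partial_n]$ and $\cD=\cO_A[\partial_1,\dots,\partial_n]$, filtered by order. The \emph{dimension} of a finitely generated $D$-module is the degree of its Hilbert polynomial. A module is \emph{pure} if all its non-zero submodules have the same dimension. Write $N_j(k)=\binom{k+j}{j}$.

Fix an effective divisor $E$ with $\deg E\le e$, and let $\cN=\cD\cdot\cO(-E)$. These operators send sections of $\cO(E)$ to regular functions, and $\gr\cN=\cO(-E)\otimes\Sym W$. For a left ideal $I\subset D$ put
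\[M(I)=\cN/(\cN\cap I).\]
This is a coherent $\cD$-module without $\cO_A$-torsion, with generic fibre $D/I$. Let $F_k$ be the image in it of the operators $\cN_k$ of order at most $k$, and let $r_k$ be the rank of $F_k$.

Order the exponents $\beta\in\mathbb N^n$ by degree and then lexicographically. Let $\Sigma$ be the set of leading exponents of $I$. The leading coefficients of local sections of $\cN\cap I$ with leading exponent $\beta$ generate a subsheaf $\mathfrak a_\beta\subset\cO(-E)$, which is non-zero exactly when $\beta\in\Sigma$. In that case $\cO(-E)/\mathfrak a_\beta$ is a torsion sheaf. Let $B_\beta$ be its divisor and $b(\beta)=\deg B_\beta$. Composing with $\partial^\gamma$ shows that $B_{\beta+\gamma}\le B_\beta$. Since $F_k$ is filtered by the sheaves $\cO(-E)/\mathfrak a_\beta$,
\begin{equation}\label{count}
r_k=\#\{\beta\notin\Sigma:|\beta|\le k\},\qquad
\deg F_k=-r_k\deg E+\sum_{\beta\in\Sigma,\ |\beta|\le k}b(\beta).
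\end{equation}
Suppose that $I$ contains a non-zero operator of order at most $m$, with leading exponent $\mu$. Each $\beta\notin\Sigma$ has $\beta_i<\mu_i$ for some $i$, so
\begin{equation}\label{rank}
r_k\le mN_{n-1}(k).
\end{equation}

\begin{lemma}\label{counting}
Let $n\ge2$ and let $I$ be as in \eqref{rank}. Let $s\ge(e+1)m$ be an integer bounding the coordinates of the minimal elements of $\Sigma$. If $\deg F_k=O(k^{n-2})$, then for large $k$
\[-\deg F_k\le(2n-1)ems\,N_{n-2}(k).\]
\end{lemma}

\begin{proof}
Let $d_i$ be the least value of $\beta_i$ on $\Sigma$, and let $d=\sum d_i\le m$. The set $\Sigma$ contains every $\beta$ with $\beta_i\ge d_i$ and all other coordinates at least $s$. So if $\beta\notin\Sigma$, then for some $i$ either $\beta_i<d_i$, or $\beta_i<\mu_i$ and another coordinate is less than $s$. Hence
\begin{equation}\label{ranktwo}
r_k=dN_{n-1}(k)+O(k^{n-2}),\qquad r_k\le dN_{n-1}(k)+(n-1)ms\,N_{n-2}(k).
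\end{equation}

For $j\ge d_i$ let $b_{ij}$ be the least value of $b$ on $\Sigma\cap\{\beta_i=j\}$. It is taken whenever the other coordinates are large, and it does not increase with $j$. For $t\ge s$ the sets
\[\{\beta:\beta_i=j,\ \beta_l\ge t\text{ for }l\ne i\},\qquad d_i\le j<t,\]
are disjoint subsets of $\Sigma$. Thus, for large $k$,
\begin{equation}\label{lower}
\deg F_k\ge-r_k\deg E+N_{n-1}(k-nt)\sum_{i}\sum_{d_i\le j<t}b_{ij}.
\end{equation}
Comparing leading terms gives $\sum_{i,j}b_{ij}\le d\deg E\le em$. By (D1) at most $em$ of the $b_{ij}$ are non-zero, so $b_{ij}=0$ for $j\ge s$.

Now take $t$ so large that $b=b_{ij}$ on each of the sets above, and $b=0$ where all coordinates are at least $t$. The remaining points of $\Sigma$ have two coordinates less than $t$. There are $O(k^{n-2})$ of them with $|\beta|\le k$, and $b$ is bounded. So \eqref{count} and the hypothesis force $\sum b_{ij}=d\deg E$. Insert this and \eqref{ranktwo} into \eqref{lower} with $t=s$, and use $N_{n-1}(k)-N_{n-1}(k-ns)\le nsN_{n-2}(k)$.
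\end{proof}

\section{Constant characteristics}

In this section and the next, $n\ge2$ and $H\subset H^0(A,\cO(E))\subset K$ is a vector space killed by a non-zero operator of order at most $m$. Let $I(H)\subset D$ be the annihilator of $H$. Fix an integer
\begin{equation}\label{kbound}
k>n\bigl((e+1)m-1\bigr),
\end{equation}
and put $\mathcal J=\cN_k\cap I(H)$. Let $\PP$ be the projective space with coordinate ring $\Sym W$. The principal symbol of a section of $\cN$ of order $j$ is a local section of $\cO(-E)\boxtimes\cO(j)$ on $A\times\PP$.

\begin{lemma}\label{constant}
An irreducible hypersurface $Z\subset A\times\PP$ on which the symbols of all local sections of $\mathcal J$ vanish has the form $A\times Y$.
\end{lemma}

\begin{proof}
Applying operators to $H$ embeds $\cN_k/\mathcal J$ in $H^*\otimes\cO_A$, so its degree is at most zero. Let $r$ be its rank and $\rho=N_n(k)-r$ the rank of $\mathcal J$. Then
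\begin{equation}\label{degJ}
\deg\mathcal J\ge-(\rho+r)\deg E.
\end{equation}
Write $\cO(Z)=\mathcal B\boxtimes\cO(l)$. If $Z$ is not of the stated form, then $\mathcal B$ is effective and non-trivial, so $\deg\mathcal B\ge1$. Dividing by the equation of $Z$ embeds the sheaf of symbols of order $j$ of $\mathcal J$ in $\cO(-E)\otimes\mathcal B^{-1}\otimes\Sym^{j-l}W$. Hence $\deg\mathcal J\le-\rho(\deg E+1)$, and so $\rho\le er$. By \eqref{rank} we get $N_n(k)\le(e+1)mN_{n-1}(k)$, which contradicts \eqref{kbound}.
\end{proof}

Let $I_0\subset D$ be the left ideal generated by the operators of order at most $k$ in $I(H)$. Define $I\supset I_0$ by requiring $I/I_0$ to be the largest submodule of $D/I_0$ of dimension at most $n-2$. Put
\[M=M(I),\qquad H_0=\{h\in H: Ih=0\}.\]
If $I=D$ then $H_0=0$. Otherwise $D/I$ is pure of dimension $n-1$, and we assume this until the end of Section 4.

\begin{proposition}\label{symbol}
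The module $\gr M$ is killed by a non-zero homogeneous polynomial $p\in\Sym W$ with constant coefficients.
\end{proposition}

\begin{proof}
We use the Gabber--Kashiwara theorem \cite[Appendix IV]{Bj}. It concerns a finitely generated module over a filtered ring whose graded ring is a smooth commutative affine domain. If all non-zero submodules have characteristic varieties of the same dimension, then the characteristic variety of the module is equidimensional.

Since $M$ is torsion-free and $D/I$ is pure, this applies over each affine open set of $A$. So the support of $\gr M$ is a union of hypersurfaces of $A\times W^*$. By Lemma \ref{constant} each is the product of $A$ and a cone.
\end{proof}

\section{Spectral varieties}

Let $\hat A$ be the dual variety and $\cP$ the Poincar\'e bundle. Let $G$ be the group of line bundles from $\hat A$ equipped with a flat connection along $W$. It is an extension
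\[0\to W^*\to G\xrightarrow{\ \pi\ }\hat A\to0.\]
Each $w\in W$ gives local fibre coordinates $\zeta_w$, and the universal connection is locally $\nabla^0_w+\zeta_w$, with $\nabla^0$ pulled back from $\hat A$. On overlaps $\zeta_w$ changes by a cocycle representing, up to sign, $w\in V=H^1(\hat A,\cO)$. We complete $G$ to a projective bundle $\bar G$ by adding the divisor $T=\hat A\times\PP$. Its normal bundle is $\cO_\PP(1)$, so $T$ is nef.

Mukai's transform and its inverse, up to shift, are
\[\Phi(\mathcal F)=Rp_{\hat A*}(\cP^{-1}\otimes p_A^*\mathcal F),\qquad \Psi(\mathcal G)=Rp_{A*}(\cP\otimes p_{\hat A}^*\mathcal G).\]
They lift to equivalences between the bounded derived categories of quasi-coherent $\cD$-modules and $\cO_G$-modules \cite{Lau,Ro}; for general $W$ see \cite[\S2]{PR}. The transform of the filtered algebra $\cD$ is $\pi_*\cO_G$, filtered by degree in $\zeta$. A point $x\in G$ corresponds to the line bundle with connection $\cP_x$. A \emph{Bloch solution} at $x$ is a non-zero section of $\cP_x(E)$ killed by the operators in question, acting through the connection.

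Call a closed subset $X\subset G$ \emph{narrow} if the image of $\bar X\cap T$ in $\PP$ is not the whole of $\PP$. The next lemma is proved in Appendix 1.

\begin{lemma}\label{narrow}
An irreducible narrow variety $X$ is affine and has dimension at most $n-1$. If $\dim X>0$, then $T$ is big on $\bar X$.
\end{lemma}

Consequently $\Psi$ is exact on coherent sheaves with narrow support, and kills none of them except zero.

\begin{proposition}\label{spectral}
We have $M\cong\Psi(S)$ for a coherent sheaf $S$ on $G$ with narrow support.
\end{proposition}

\begin{proof}
Filter $S^i=\Phi^i(M)$ by the images of the $\Phi^i(F_j)$. By the long exact sequences, $\gr S^i$ is a subquotient of $\bigoplus_j\Phi^i(\gr_jM)$. The latter is finitely generated over $\cO_{\hat A}\otimes\Sym W$, because $A$ is proper, and is killed by $p$. So $S^i$ is coherent, and the closure of its support meets $T$ inside $\hat A\times\{p=0\}$.

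Each $\Psi(S^i)$ is therefore a sheaf, and is the $i$th cohomology of $\Psi\Phi(M)=M[-g]$. Hence $S^i=0$ for $i\ne g$, and we take $S=S^g$.
\end{proof}

A non-constant map from a smooth projective curve $\Gamma$ to $\hat A$ gives $\iota:A\to J\Gamma$ by pulling back line bundles. Its kernel is finite since $A$ is simple. On cohomology $\Psi$ takes the image of $[\Gamma]$ to $-\iota^*[\Theta_\Gamma]$; this is the formula for the first Chern class of a Picard bundle \cite[Ch.~VII]{ACGH}. So $[\Gamma]\mapsto\deg\iota^*\Theta_\Gamma$ extends to a linear function $\gamma$ on classes of $1$-cycles of $\hat A$. For irreducible narrow $X$ of dimension $n-1$ put
\[\gamma(X)=\gamma\bigl(\pi_*(T^{n-2}\cdot\bar X)\bigr).\]
Let $\gamma(S)=\sum m_i\gamma(X_i)$, the sum over the components of dimension $n-1$ of the support of $S$, where $m_i$ is the length of $S$ along $X_i$.

\begin{lemma}\label{curve}
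We have $\gamma(X)\ge0$. If $X$ is not contained in a fibre of $\pi$, there are $\Gamma$ and $\iota$ as above with $\deg\iota^*\Theta_\Gamma\le\gamma(X)$.
\end{lemma}

\begin{proof}
The class $T^{n-2}\cdot\bar X$ is that of an effective integral $1$-cycle. This is clear for $n=2$, and for $n\ge3$ we cut $\bar X\cap T$ by $n-3$ general hyperplanes of $\PP$. It remains to see that $\pi$ does not contract the whole cycle.

Let $Q$ be the pull-back to $\bar X$ of a general very ample divisor of $\hat A$. It is nef, effective and non-zero. Write $T=T_1+T_2$ on $\bar X$, with $T_1$ an ample and $T_2$ an effective $\mathbb Q$-divisor. Replacing one factor at a time gives $T^{n-2}Q\ge T_1^{n-2}Q>0$.
\end{proof}

\begin{proposition}\label{degree}
Let $S$ be any coherent sheaf with narrow support, and $F$ any good filtration of $\Psi(S)$. Then the dimension of the generic fibre of $\Psi(S)$ is that of the support of $S$, and
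\[\deg F_j=O(j^{n-2}),\qquad-\deg F_j\ge\bigl(\gamma(S)+o(1)\bigr)N_{n-2}(j).\]
\end{proposition}

\begin{proof}
Since its support is affine, $S$ has a finite filtration with quotients $\cO_X$, $X$ integral. Good filtrations induce good filtrations on subquotients, and rank and degree are additive. So we may take $S=\cO_X$. The case of a point is trivial. Let $\delta=\dim X>0$.

Since $X$ is affine, Goodman's theorem \cite[II.6.1]{Ha} gives a blow-up $\tilde X$ of $\bar X$, centred in the boundary, on which $\tilde X\setminus X$ is the support of an ample effective divisor $T'$. By Fujita's vanishing theorem \cite[1.4.35]{Laz2} there is a multiple $\mathcal L=\cO(cT')$ whose product with any nef line bundle has no higher cohomology. Therefore
\[F'_j=\Psi\bigl(R\pi_*\mathcal L(jT)\bigr),\qquad j\ge0,\]
is a vector bundle, and these bundles exhaust $\Psi(\cO_X)$. The universal connection has a simple pole along $T$, so $WF'_j\subset F'_{j+1}$. For $j\ge1$,
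\[F'_j/F'_{j-1}\subset\Psi^0(\mathcal G_j),\qquad\mathcal G_j=\pi_*\bigl(\mathcal L(jT)|_T\bigr),\]
and $W$ acts on these quotients through the coordinates of $\PP$. Hence $\gr^{F'}$ is finitely generated over $\cO_A\otimes\Sym W$ and is killed by a non-zero constant polynomial. In particular $F'$ is good, and
\[F'_{j-a}\subset F_j\subset F'_{j+a}\]
for some $a$ and all large $j$.

By Riemann--Roch the rank of $F'_j$ has leading term $(T^\delta\cdot\bar X)j^\delta/\delta!$, which gives the statement on dimension. The first Chern class of $F'_j$ is the transform of the one-dimensional component of $\mathrm{ch}\,R\pi_*\mathcal L(jT)$. So $-\deg F'_j$ is a polynomial in $j$ of degree at most $\delta-1$, in which $j^{\delta-1}/(\delta-1)!$ has coefficient $\gamma(\pi_*(T^{\delta-1}\cdot\bar X))$.

It remains to compare $F_j$ with $F'_{j-a}$. The quotient is filtered by the $2a$ sheaves
\[Q^l_j=(F_j\cap F'_{j+l})/(F_j\cap F'_{j+l-1}),\qquad-a<l\le a.\]
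For fixed $l$ their sum over $j$ is a graded submodule of $\gr^{F'}$. It is thus finitely generated over a polynomial ring in $n-1$ variables over $\cO_A$, and so $\deg Q^l_j=O(j^{n-2})$.

Finally $\deg Q^l_j\le0$. For any coherent $\mathcal G$ the sheaf $\Psi^0(\mathcal G)$ is torsion-free. The kernels of its maps to $\Psi(\mathcal G\otimes\cO_Z)$, for finite subschemes $Z\subset\hat A$, are saturated and have zero intersection. By induction on rank one of them is zero, and (D2) applies.
\end{proof}

We return to $M=\Psi(S)$. Purity of $D/I$ and the statement on dimension show that every non-zero subsheaf of $S$ has support of dimension $n-1$. Lemma \ref{counting} and Proposition \ref{degree} give
\begin{equation}\label{gamma}
\gamma(S)\le(2n-1)ems,
\end{equation}
with $s$ chosen for $I$ as in Lemma \ref{counting}.

Homomorphisms $M\to\cP_x$ are the same as solutions of $I$ in $H^0(\cP_x(E))$, and
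\begin{equation}\label{bloch}
\Hom_\cD(M,\cP_x)=\Hom_G(S,\C_x).
\end{equation}
So every point of the support of $S$ carries a Bloch solution. Taking $x=0$ shows that \emph{$S$ needs at least $\dim H_0$ generators at the origin}.

\section{Differential relations in two variables}

\begin{theorem}\label{lineartwo}
Let $n=2$ and $s=(2e+3)m$. Suppose that $H\subset H^0(\cO(E))$ is killed by a non-zero operator of order at most $m$, and that $\dim H>ms$.
\begin{itemize}
\item[(i)] There is an effective $1$-cycle $Z$ on $\hat A$ with $\gamma(Z)\le3ems$ and $\mult_0Z\ge\dim H-ms$.
\item[(ii)] There are $\Gamma$, $\iota$ and $\Delta$ with $\deg\iota^*\Theta_\Gamma\le3ems$ and $\deg\Delta\le m$, such that $d\iota(W)$ lies in the image of $H^0(\cO_\Delta(\Delta))$. Each point of $\Gamma\setminus\Delta$ carries a common Bloch solution of the operators of order at most $m$ that kill $H$.
\end{itemize}
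\end{theorem}

\begin{proof}
Let $c_j\le m$ be the number of exponents of degree $j$ that are not leading exponents of $I(H)$. For $j\ge m$ we have $c_{j+1}\le c_j$. Equality means that the leading exponents of degree $j$ are consecutive and generate those of degree $j+1$. So there is a $k$ with
\[2(e+1)m-1\le k\le s-1,\qquad c_{k+1}=c_k.\]
We use this $k$ in Section 3.

Take elements of $I(H)$ realizing the minimal leading exponents of degree at most $k$. Adjacent leading monomials have least common multiple of degree at most $k+1$, since those of degree $k$ are consecutive. Their $S$-polynomials lie in $I(H)$ and have order at most $k+1$, so they reduce to zero. These elements are therefore a Gr\"obner basis of $I_0$.

It follows that the leading exponents of $I_0$ fill a quadrant $(d_1,d_2)+\mathbb N^2$, apart from at most $mk$ points of degree less than $k$. Since $I/I_0$ is finite-dimensional, the leading exponents of $I$ lie in the same quadrant. Thus $\dim_KI/I_0\le mk$, and $s$ is admissible in Lemma \ref{counting}.

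The kernel of $H\to\Hom_D(I/I_0,K)$ is $H_0$. By the Wronskian criterion the target has dimension at most $mk$ over $\C$. Hence $\dim H_0\ge\dim H-mk>m$, and in particular $I\ne D$.

The sheaf $S$ is pure of dimension one. Comparing the ranks of $F_j$ and $F'_j$ gives
\[\sum m_i\,(T\cdot\bar X_i)=d_1+d_2\le m.\]
A Cohen--Macaulay module needs no more generators than its multiplicity, so $\sum m_i\mult_0X_i\ge\dim H_0$. A component lying in the fibre $W^*$ is a plane curve of degree $T\cdot\bar X_i$. Such components therefore contribute at most $m$ to the last sum. For the others, $\mult_0\pi_*\bar X_i\ge\mult_0X_i$. So $Z=\sum m_i\pi_*\bar X_i$ satisfies (i), by \eqref{gamma}.

As $Z\ne0$, some $X_i$ is not in a fibre. Let $\Gamma$ be the normalization of $\bar X_i$ and $\Delta$ the pull-back of $T$. The local functions $\zeta_w$ have poles bounded by $\Delta$, and their differences represent $\pm d\iota(w)$. Together with \eqref{bloch} this proves (ii).
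\end{proof}

\subsection{Remark}
The image of $H^0(\cO_\Delta(\Delta))$ consists of the period vectors of normalized differentials of the second kind with poles on $\Delta$, of orders at most one more than the multiplicities of $\Delta$. These are the directions of the flows in Krichever's construction \cite{Kr1}. Here they appear without a Lax pair having been given.

\section{Differential relations in any number of variables}

In this section \emph{bounded} means bounded by a function of $n,m,e$. A matrix over $D$ is bounded if its size, the orders of its entries and the degrees of their coefficients are. Appendix 2 shows that the usual constructions of linear algebra over $D$ preserve boundedness.

\begin{theorem}\label{linear}
Let $H\subset H^0(\cO(E))$ be killed by a non-zero operator of order at most $m$ in $n$ variables. Then either $\dim H$ is bounded, or there are $\Gamma$ and $\iota$ with $\deg\iota^*\Theta_\Gamma$ bounded.
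\end{theorem}

\begin{proof}
We use induction on $n$. For $n=1$ the Wronskian gives $\dim H\le m$. Let $n\ge2$ and take $k=n(e+1)m$ in Section 3.

\emph{The ideals $I_0$ and $I$ have bounded generators.} The sheaf $\mathcal J$ lies in the trivial bundle of operators of order at most $k$ in $\cD$. Its Pl\"ucker coordinates are sections of $(\det\mathcal J)^{-1}$, whose degree is at most $eN_n(k)$ by \eqref{degJ}. The entries of the echelon basis are ratios of these, so $I_0$ has bounded generators.

Next, $I$ is the double dual $I_0^{**}\subset D^{**}=D$. To see this, recall that $D$ is Auslander regular, and that the first non-zero $\Ext^i(N,D)$ occurs for $i=n-\dim N$ \cite[Appendix IV]{Bj}. So $I_0^{**}/I_0$ has dimension at most $n-2$, which gives $I_0^{**}\subset I$. Also $I^*=I_0^*$, which gives $I\subset I_0^{**}$. By Lemma \ref{groebner}, $I$ has a bounded Gr\"obner basis $Q_1,\dots,Q_t$. In particular $s$ can be chosen bounded.

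\emph{We may assume that $H_0$ has bounded codimension.} The submodule of $D/I_0$ generated by $Q_j$ has a bounded presentation and dimension at most $n-2$. Its Hilbert function is thus at most $c(l+1)^{n-2}$, with $c$ bounded. There are $N_{n-1}(l)$ monomials of order at most $l$ in $\partial_1,\dots,\partial_{n-1}$. So some non-zero $P_j\in K[\partial_1,\dots,\partial_{n-1}]$ of bounded order satisfies $P_jQ_j\in I_0$.

The space $Q_jH$ is killed by $P_j$, and its poles are bounded by a divisor of bounded degree. By induction, either we have the required curve or every $Q_jH$ has bounded dimension. In the second case $H_0=\bigcap\ker Q_j$ has bounded codimension in $H$. If $I=D$ we are done, so let $I\ne D$.

\emph{The spectral variety.} All components of the support of $S$ have dimension $n-1$. If one of them is not in a fibre of $\pi$, then Lemma \ref{curve} and \eqref{gamma} give the required curve. Otherwise we show that $S$ has a bounded number of generators at the origin. This bounds $\dim H_0$ and finishes the proof.

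Let $S_0$ be the direct summand of $S$ supported in the fibre over $0\in\hat A$. It lives over a finite subscheme $Z\subset\hat A$. Choose a section of $G$ over $Z$ through the origin. Then $S_0$ is a finitely generated module over $\cO_Z\otimes R$, and so over $R=\Sym W$.

Let $K'$ be the field of germs of analytic meromorphic functions at a point of $A$, and $D'=K'[\partial_1,\dots,\partial_n]$. Near that point $\cP|_{A\times Z}$ has a generator which is horizontal along $W$. Hence
\[K'\otimes\Psi(S_0)\cong D'\otimes_RS_0,\]
and this is a direct summand of $D'\otimes_D(D/I)$. The ring $D'$ is flat over both $R$ and $D$. So these extensions of scalars commute with $\Ext$ into the ring, and they preserve Hilbert polynomials. (We turn right modules into left modules by $\partial_i\mapsto-\partial_i$.)

Call a module \emph{derived from} $S_0$ if it arises from $S_0$ by at most $n$ operations $\Ext^i_R(\,\cdot\,,R)$. Let $N$ be such a module, of codimension $c$ at the origin. Its multiplicity there equals that of $\Ext^c_R(N,R)$. It is therefore at most the degree of the codimension $c$ part of that module. After extension to $D'$, that module is a summand of an iterated $\Ext$ of $D/I$ of dimension at most $n-c$. By Lemma \ref{groebner} its degree is bounded.

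Finally, for a module $N$ of dimension $\delta$ over the local ring $R_0$ of $R$ at the origin, Vasconcelos \cite{Va} defines
\[\hdeg N=\mult N+\sum_{i=0}^{\delta-1}\binom{\delta-1}{i}\hdeg\Ext^{n-i}(N,R_0).\]
It is known that $N$ is generated by at most $\hdeg N$ elements \cite{Va,DGV}. The recursion for $S_0$ involves only modules derived from $S_0$, so $\hdeg S_0$ is bounded.
\end{proof}

\section{Identities for $\wp$-functions}

\begin{proof}[Proof of Theorems \ref{main} and \ref{maintwo}]
Take a relation $F(\partial^\beta f)=0$ of least degree. Some partial derivative $F_\beta$ is then non-zero when evaluated on the derivatives of $f$, so the operator $L=\sum F_\beta\,\partial^\beta$ is non-zero. Differentiating the relation along $v\in V$ gives $L(\partial_vf)=0$.

The space $H=\{\partial_vf:v\in V\}$ has dimension $g$, and its poles are bounded by twice the polar divisor of $f$. Apply Theorems \ref{linear} and \ref{lineartwo} with $2e$ in place of $e$. The linearization of any other relation of order at most $m$ also kills $H$, and so is covered by Theorem \ref{lineartwo}(ii).
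\end{proof}

Now let $(A,\Theta)$ be simple and principally polarized, and identify $\hat A$ with $A$. Then $\gamma(Z)=Z\cdot\Theta/g$ for every $1$-cycle $Z$ \cite[(3.3), (3.4)]{De}. Put $\wp_{ij}=-\partial_i\partial_j\log\theta$, with further indices denoting further derivatives. The Kleinian and covariant normalizations of \cite{BEL,At} only add constants to the $\wp_{ij}$.

\begin{corollary}\label{wp}
For all $n$ and $m$ there is a constant $C$ with the following property. Suppose that $g>C$ and that the functions $\wp_{ij},\wp_{ijk},\dots$, with at most $m$ indices taken from $\{1,\dots,n\}$, satisfy a non-trivial polynomial identity. Then $A$ contains an irreducible curve of degree at most $Cg$ and geometric genus at most $4C^2g$. The moduli points of such $A$ lie in a countable union of subvarieties of dimension at most $12C^2g$.
\end{corollary}

This includes every non-trivial Hirota equation of order at most $m$ in $n$ directions. The same conclusion holds under the hypotheses of Theorem \ref{main}.

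\begin{proof}
As above, a non-zero $L\in D$ of order at most $m$ kills every $\partial_v\log\theta$. A count of dimensions gives non-zero $P,Q\in D$ of bounded order with $P\partial_1=QL$. So $P$ kills the functions $\partial_1\partial_v\log\theta$. For $v\ne0$ these have poles of order exactly two along $\Theta$, so they form a space of dimension $g$. Theorem \ref{linear} gives a curve of degree at most $Cg$.

By \cite[Theorem 5.1]{De}, a generating curve of degree $d$ has geometric genus less than $(2d-1)^2/(2g-2)$, which here is at most $4C^2g$. Finally $A$ is a quotient of the Jacobian of this curve. So $(A,\Theta)$ is defined over a field of transcendence degree at most $12C^2g$ over $\mathbb Q$.
\end{proof}

Recall that the Seshadri constant $\varepsilon(A,\Theta)$ is the infimum of $Z\cdot\Theta/\mult_0Z$ over effective $1$-cycles through the origin.

\begin{corollary}
If a non-constant function of degree at most $e$ on $A$ satisfies an equation of order $m$ in two variables, then
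\[\varepsilon(A,\Theta)\le12e(4e+3)m^2.\]
If $(A,\Theta)$ is very general, then $m>\sqrt g/(31e)$.
\end{corollary}

\begin{proof}
Put $s=(4e+3)m$. If $g<2ms$, use the bound $\varepsilon\le(g!)^{1/g}\le g$. Otherwise Theorem \ref{lineartwo}(i), with $2e$ in place of $e$, gives $Z\cdot\Theta\le6emsg$ and $\mult_0Z\ge g/2$. On a very general $A$, Lazarsfeld \cite{Laz1} proved that $\varepsilon\ge\frac14(2\,g!)^{1/g}$, which exceeds $g/11$.
\end{proof}

Every function satisfies an equation in two variables as soon as $\binom{m+2}2>g$. So for fixed $e$ the lower bound is sharp up to a constant factor.

\section{Conclusions}

Small differential identities on a simple abelian variety of large dimension always signal a curve. A search for analogues of the equations of Baker and Athorne, of bounded order and in boundedly many directions, can therefore be confined to subvarieties of Jacobians of bounded exponent, up to isogeny. Some hypothesis like simplicity is needed, since the Weierstrass equation holds on the product of an elliptic curve with any abelian variety.

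The theorems do not say which curves occur. For the particular equations treated in \cite{Sh,Kr2,GK} the known conclusions are sharper than ours. For $n\ge3$ our constant is computable but very large. It would be interesting to know whether, for identities among the $\wp$-functions of a principal polarization, the exponent has an absolute bound once $g$ is large. A second problem is to extend the method to difference equations, and so to arbitrary multisecants of the Kummer variety.

\section{Appendix 1}

Here we prove Lemma \ref{narrow}. The main step is a Newton--Puiseux expansion along the boundary. Let $Y\subset\PP$ be the image of $\bar X\cap T$, and let $\delta=\dim Y+1\le n-1$, with $\delta=0$ if $Y$ is empty. We first show that $\dim X=\delta$.

We use the following remark. If a smooth projective curve maps non-trivially to $\hat A$, then $d\iota:H^1(\hat A,\cO)\to H^1(\Gamma,\cO)$ is injective. So no non-zero $w\in W$ becomes trivial in $H^1(\cO)$ on a projective variety of positive dimension which is finite over $\hat A$. If $Y$ is empty, then $X$ is complete and finite over $\hat A$, and the functions $\zeta_w$ trivialize $w$ on it. Thus $X$ is a point.

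Let $\delta\ge1$. Clearly $\dim X\ge\delta$; suppose that $\dim X>\delta$. Pass to the normalization of $\bar X$. Choose a general point of a component of $Y$ of largest dimension, and a small ball $U\subset Y$ about it. Choose the basis of $W$ so that, over $U$, $1/\zeta_1$ is an equation of $T$ and $z=(\zeta_2/\zeta_1,\dots,\zeta_\delta/\zeta_1)$ gives coordinates on $U$. Put $\eta=\zeta_{\delta+1}$. On overlaps of charts write $\zeta_i'=\zeta_i+b_i$.

Let $B$ be a connected component of the reduced boundary over $U$. By Stein factorization $B\to U$ is proper with connected fibres, and holomorphic functions on $B$ come from $U$. The fibres have positive dimension. Let $q$ be a common multiple of the pole orders of $\zeta_1$ along the components of the boundary.

We construct local meromorphic functions $\varphi$ near $B$ whose differences on overlaps are holomorphic and satisfy
\begin{equation}\label{cocycle}
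(\varphi'-\varphi)|_B=\sum_{i\le\delta}a_i(z)b_i
\end{equation}
for some holomorphic functions $a_i$ on $U$. Start with $\varphi=0$. If $\eta-\varphi$ has a pole, let $\rho$ be the largest ratio of its pole order to that of $\zeta_1$ along a component of $B$. Then $\rho\in\frac1q\mathbb Z$, and initially $\rho\le1$.

By normality $u=(\eta-\varphi)^q\zeta_1^{-q\rho}$ is holomorphic near $B$. Its restriction to $B$ is independent of the chart and is not identically zero. After replacing $U$ by a smaller ball, that restriction is $c(z)^q$ with $c$ holomorphic and nowhere zero. Let $u^{1/q}$ be the root equal to $c(z)$ on $B$, and put $t=(\eta-\varphi)/u^{1/q}$. Then $t^q=\zeta_1^{q\rho}$, and on overlaps $t'=t(1+b_1/\zeta_1)^\rho$. Hence
\[c(z')t'-c(z)t=\frac t{\zeta_1}\cdot\zeta_1\Bigl[c(z')\bigl(1+b_1/\zeta_1\bigr)^\rho-c(z)\Bigr].\]
The second factor is holomorphic, and on $B$ it has the form of the right side of \eqref{cocycle}. The first factor is holomorphic; it vanishes on $B$ if $\rho<1$ and is constant if $\rho=1$. So $\varphi+c(z)t$ again satisfies \eqref{cocycle}. Moreover
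\[\eta-\varphi-c(z)t=t\bigl(u^{1/q}-c(z)\bigr)\]
has a smaller value of $\rho$.

After at most $q$ steps $\eta-\varphi$ is holomorphic. On a fibre of $B\to U$ it trivializes the cocycle $b_{\delta+1}-\sum a_ib_i$, whose coefficients are constant there. This cocycle represents a non-zero element of $W$, and the fibre is finite over $\hat A$. This contradicts the remark above.

Thus $\dim X=\delta\le n-1$. If $\delta>0$, some component of $\bar X\cap T$ is generically finite over its image in $\PP$. So $T^\delta\cdot\bar X>0$, and the nef divisor $T$ is big on $\bar X$.

We prove that $X$ is affine by induction on its dimension. Write a multiple of $T$ on $\bar X$ as $T_1+T_2$, with $T_1$ an ample and $T_2$ an effective Cartier divisor. Let $\mathcal F$ be coherent on $\bar X$. By Fujita's theorem, for large $l$ the sheaves $\mathcal F(lT_1+jT)$, $j\ge0$, have no higher cohomology. Letting $j\to\infty$ gives $H^i(X,\mathcal F(-lT_2))=0$ for $i>0$. On $X$ the kernel and cokernel of $\mathcal F(-lT_2)\to\mathcal F$ are supported on $X\cap T_2$, which is affine by induction. So $H^i(X,\mathcal F)=0$ for $i>0$, and $X$ is affine by Serre's criterion. \qed

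\section{Appendix 2}

Here we record the standard uniformity statement used in Section 6.

\begin{lemma}\label{groebner}
The row module of a bounded matrix over $D$ has a bounded Gr\"obner basis, and the relations among the rows have bounded generators. Consequently, for a module with a bounded presentation, the dual, the modules $\Ext^i(\,\cdot\,,D)$ and the submodule generated by a bounded element have bounded presentations, and the map to the double dual is given by a bounded matrix. If the module has dimension $\delta$, its Hilbert function is at most $c(l+1)^\delta$ with $c$ bounded.
\end{lemma}

\begin{proof}
Run Buchberger's algorithm in rounds, for a monomial order refining the order of operators. In each round adjoin the non-zero remainders of all $S$-polynomials. A round at most doubles the largest order. Every round but the last produces a leading monomial divisible by none of the earlier ones. By the lemmas of Dickson and K\"onig, a sequence of such monomials whose $i$th term has degree at most $2^ic$ has length bounded in terms of $c$, $n$ and the number of columns.

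So the algorithm uses a bounded number of field operations and differentiations. By Schreyer's theorem the same computation gives the relations. The coefficients keep bounded degree, because
\[\deg(f_1\pm f_2),\ \deg(f_1f_2)\le\deg f_1+\deg f_2,\qquad\deg(1/f)=\deg f,\qquad\deg\partial_if\le2\deg f.\]
The other constructions take a bounded number of such computations, divisions and transpositions. The Hilbert function depends only on the leading monomials, for which there are boundedly many possibilities.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \emph{Geometry of algebraic curves I}, Springer, 1985.
\bibitem{At} C. Athorne, \emph{Identities for hyperelliptic $\wp$-functions of genus one, two and three in covariant form}, arXiv:0808.3103.
\bibitem{Ba} H. F. Baker, \emph{On a system of differential equations leading to periodic functions}, Acta Math. 27 (1903).
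\bibitem{Bj} J.-E. Bj\"ork, \emph{Analytic $\mathcal D$-modules and applications}, Kluwer, 1993.
\bibitem{BEL} V. M. Buchstaber, V. Z. Enolskii and D. V. Leykin, \emph{Kleinian functions, hyperelliptic Jacobians and applications}, Rev. Math. Math. Phys. 10 (1997).
\bibitem{De} O. Debarre, \emph{Degrees of curves in abelian varieties}, Bull. Soc. Math. France 122 (1994); arXiv:alg-geom/9210005.
\bibitem{DGV} L. R. Doering, T. Gunston and W. V. Vasconcelos, \emph{Cohomological degrees and Hilbert functions of graded modules}, Amer. J. Math. 120 (1998).
\bibitem{GW} F. Gesztesy and R. Weikard, \emph{Picard potentials and Hill's equation on a torus}, Acta Math. 176 (1996).
\bibitem{GK} S. Grushevsky and I. Krichever, \emph{Integrable discrete Schr\"odinger equations and a characterization of Prym varieties by a pair of quadrisecants}, Duke Math. J. 152 (2010).
\bibitem{GS} S. Grushevsky and A. Shatsila, \emph{The $\Gamma_{00}$ conjecture and hyperelliptic Jacobians}, arXiv:2612.06158.
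\bibitem{Ha} R. Hartshorne, \emph{Ample subvarieties of algebraic varieties}, Lecture Notes in Math. 156, Springer, 1970.
\bibitem{Kr1} I. Krichever, \emph{Methods of algebraic geometry in the theory of non-linear equations}, Russian Math. Surveys 32 (1977).
\bibitem{Kr2} I. Krichever, \emph{Characterizing Jacobians via trisecants of the Kummer variety}, Ann. of Math. 172 (2010).
\bibitem{KS1} I. Krichever and T. Shiota, \emph{Abelian solutions of the KP equation}, arXiv:0804.0274.
\bibitem{KS2} I. Krichever and T. Shiota, \emph{Abelian solutions of the soliton equations and geometry of abelian varieties}, arXiv:0804.0794.
\bibitem{Lau} G. Laumon, \emph{Transformation de Fourier g\'en\'eralis\'ee}, arXiv:alg-geom/9603004.
\bibitem{Laz1} R. Lazarsfeld, \emph{Lengths of periods and Seshadri constants of abelian varieties}, Math. Res. Lett. 3 (1996).
\bibitem{Laz2} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.
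\bibitem{Na} A. Nakayashiki, \emph{Structure of Baker--Akhiezer modules of principally polarized abelian varieties, commuting partial differential operators and associated integrable systems}, Duke Math. J. 62 (1991).
\bibitem{PR} A. Polishchuk and M. Rothstein, \emph{Fourier transform for $D$-algebras}, arXiv:math/9901009.
\bibitem{Ro} M. Rothstein, \emph{Sheaves with connection on abelian varieties}, Duke Math. J. 84 (1996).
\bibitem{Sh} T. Shiota, \emph{Characterization of Jacobian varieties in terms of soliton equations}, Invent. Math. 83 (1986).
\bibitem{Va} W. V. Vasconcelos, \emph{The homological degree of a module}, Trans. Amer. Math. Soc. 350 (1998).
\end{thebibliography}

\end{document}
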